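\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\T}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Fluctuations of extremal eigenvalues of irregular random graphs with bounded degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a uniformly random graph on $N$ vertices with prescribed degrees between $3$ and $K+1$. If the graph is regular, its extremal eigenvalues have Tracy--Widom fluctuations of order $N^{-2/3}$. We show that this fails for every non-constant limiting degree distribution, and we describe what replaces it. Apart from at most one outlier, the largest eigenvalues lie at distance $(1+o(1))\pi^2\sqrt K/(\log_K\log N)^2$ below $2\sqrt K$. They fluctuate at the exact order $(\log N)^{-1}(\log\log N)^{-3}$ and, after unfolding, converge to a Poisson process. Their eigenvectors are localized on $O(\log N)$ vertices. The proof rests on a sharp Lifshitz tail for Galton--Watson trees.
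\end{abstract}

\maketitle

\section{Introduction}

The adjacency matrix of a random graph of small average degree is the basic example of a sparse random matrix. A central question is how sparse the graph can be while its extremal eigenvalues still behave like those of a Gaussian matrix.

For the Erd\H os--R\'enyi graph of average degree $d$, Tracy--Widom fluctuations were proved for $d\ge N^{2/3+\eps}$ in \cite{EKYY} and for $d\ge N^{1/3+\eps}$ in \cite{LS}. For smaller polynomial degrees a Gaussian term dominates \cite{HLY,HK}. Lee \cite{Lee} constructed the full sequence of random corrections to the edge and recovered rigidity at scale $N^{-2/3}$ for $d\ge N^\eps$. Huang and Yau \cite{HY} then proved the Tracy--Widom law around the corrected edge. Below a constant multiple of $\log N$, the edge is instead produced by vertices of unusually large degree, and its statistics are of Poisson type \cite{ADK1,ADK2,HM}.

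Prescribing the degrees removes such vertices. For random regular graphs of fixed degree, Friedman \cite{Fri} located the second eigenvalue, and Huang, McKenzie and Yau \cite{HMY} proved edge universality. Bulk universality is now known as well; see \cite{HHW}. This leaves the natural intermediate case, in which the degrees are bounded but not all equal. One might hope that Tracy--Widom fluctuations survive there around an edge corrected by subgraph counts, as in \cite{Lee,HY}.

There is, however, a competing mechanism. A large ball in which every vertex has maximal degree carries an eigenvalue close to the norm of the regular tree. Dogon and Maor \cite{DM} observed that rare regions of this kind determine the edge of the limiting spectral measure of the random walk on the configuration model. For the Anderson model on a regular tree, the resulting doubly exponential \emph{Lifshitz tail} was studied by Bapst and Semerjian \cite{BS} and by Hoecker-Escuti and Schumacher \cite{HS}. These works concern limiting measures and do not determine the fluctuations of the extremal eigenvalues of a finite graph.

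In this paper we show that the rare regions win for every non-constant degree distribution on $\{3,\dots,K+1\}$, however small the proportion of irregular vertices. We find the location of the extremal eigenvalues, the exact order of their fluctuations, their joint limit law after unfolding, and the size of their eigenvectors (Theorem \ref{thm:main}).

There are two ingredients. The first is a description of the Lifshitz tail down to the scale on which it changes by a constant factor (Theorem \ref{thm:tail}). Since the disorder is discrete, spectral averaging is unavailable, and we add and delete branches instead. The second is a counting estimate (Proposition \ref{prop:count}), which shows that the rare regions account for all the extremal eigenvalues. On $\mathbb Z^d$ one proves such a statement by cutting space into boxes, as in \cite{BK}, but an expander cannot be cut in this way. We use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, together with a positivity argument that exploits the thinness of the tail.

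\section{Definitions and main results}

\subsection{Basic notions and conventions}
Fix $\Delta\ge4$, put $K=\Delta-1$, and fix a probability vector $p=(p_j)_{3\le j\le\Delta}$ with $0<p_\Delta<1$. The letters $c,C$ denote positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. An event holds \emph{with high probability} if its probability tends to $1$.

We write $A$ for the adjacency operator of a graph, $A_S$ for its restriction to a vertex set $S$, and $\lambda(S)=\|A_S\|$. The ball of radius $\rho$ around $x$ is $B_\rho(x)$. We set
\[
E_*=2\sqrt K,\qquad E(t)=2\sqrt K\cos(\pi/t),\qquad \sigma(t)=t^{-3}K^{-t}.
\]
Note that $E(t+1)-E(t)\asymp t^{-3}$.

\begin{definition}[Random graph with given degrees]\label{def:graph}
Fix $b>0$. Among $N$ vertices, assign degree $j$ to $N_j$ of them, where $|N_j/N-p_j|\le N^{-b}$, $N_j=0$ if $p_j=0$, and $M=\sum_j jN_j$ is even. The graph $\mathcal G$ is either the uniformly random simple graph with these degrees, or the \emph{configuration model}, obtained by pairing the $M$ half-edges uniformly. Its eigenvalues are $\lambda_1\ge\dots\ge\lambda_N$.
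\end{definition}

\begin{definition}[Density of states]
Let $\T$ be the Galton--Watson tree whose root $o$ has degree law $p$ and whose other vertices have degree law $\hat p_j=jp_j/\sum_i ip_i$. We set
\[
\cN(E)=\EE\,\ip{e_o}{\one_{[E,\infty)}(A_\T)e_o}.
\]
We write $\cN_N$ for the same function with $p$ replaced by $(N_j/N)_j$.
\end{definition}

\subsection{Main results}

\begin{theorem}[Lifshitz tail]\label{thm:tail}
For all large $t$ and all $0\le x\le K^t$,
\begin{gather}
\exp(-CK^t)\le\cN(E(t))\le\exp(-cK^t),\label{eq:tail}\\
ce^{-Cx}\le\frac{\cN(E(t)+x\sigma(t))}{\cN(E(t))}\le Ce^{-cx}.\label{eq:ratio}
\end{gather}
All constants depend only on $\Delta$ and on a lower bound for $\min(p_\Delta,1-p_\Delta)$.
\end{theorem}

For the finite graph, define
\[
\tau=\log_K\log N,\qquad \sigma_N=\frac1{\tau^3\log N},\qquad \cL_N=\sup\{E:N\cN_N(E)\ge1\}.
\]
Let $\mu_1\ge\mu_2\ge\cdots$ be the eigenvalues of $\mathcal G$ smaller than $E_*-1/\log N$, with unit eigenvectors $u_1,u_2,\dots$.

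\begin{theorem}[Extremal eigenvalues]\label{thm:main}
Let $\mathcal G$ be as in Definition \ref{def:graph}, and fix $k\ge1$.
\begin{enumerate}
\item With high probability, the list $(\mu_i)$ omits at most the eigenvalue $\lambda_1$, and $|\lambda_{N+1-i}+\mu_i|\le e^{-\tau^5}$ for $i\le k$.
\item The vector $(N\cN_N(\mu_i))_{i\le k}$ converges in law to the first $k$ points of a Poisson process of intensity one on $[0,\infty)$.
\item We have
\[
\cL_N=2\sqrt K-\frac{\pi^2\sqrt K}{\tau^2}+O(\tau^{-3}).
\]
The variables $(\mu_i-\cL_N)/\sigma_N$, $i\le k$, are tight. For every fixed $x\ge0$ and all large $N$,
\[
ce^{-Cx}\le\PP(\mu_1\ge\cL_N+x\sigma_N)\le Ce^{-cx}.
\]
\item With high probability, for $i\le k$ we have $\|u_i\|_\infty^2\asymp\tau^{-3}$, and all but $C/\tau$ of the $\ell^2$-mass of $u_i$ lies on a set of $C\log N$ vertices.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\sum_jjp_j>2\sqrt K$, then $\lambda_1$ is omitted and $\mu_i=\lambda_{i+1}$. This happens, for example, when half of the degrees are $3$ and half are $4$. By (3), no deterministic centering reduces the fluctuations to $o(\sigma_N)$. By (1), the two edges mirror each other, whereas for regular graphs they are asymptotically independent \cite{HMY}.
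\end{remark}

\begin{remark}
By (2), the variable $-\log(N\cN_N(\mu_1))$ has a Gumbel limit. We do not prove that the ratio in \eqref{eq:ratio} is asymptotically an exponential in $x$. We therefore do not claim a Gumbel limit under an affine rescaling of $\mu_1$.
\end{remark}

\section{Outline of the proof}

In Section \ref{sec:tail} we show that the top of the spectrum of $\T$ comes from rare finite subtrees, called islands. Copies of islands in $\mathcal G$ give approximate eigenvectors, and the number of them above $E$ has mean close to $N\cN_N(E)$. The next proposition, proved in Section \ref{sec:count}, gives the matching upper bound, so there is no room for other eigenvalues.

\begin{proposition}[Counting estimate]\label{prop:count}
In the configuration model the following hold.
\begin{enumerate}
\item With high probability, $\max(\lambda_2,-\lambda_N)<E_*-1/\log N$.
\item Let $t=\tau+O(1)$ and $E\ge E(t)$. The expected number of eigenvalues of $A$, or of $-A$, in $[E,E_*-1/\log N]$ is at most $N\cN_N(E-e^{-t^6})+o(1)$.
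\end{enumerate}
\end{proposition}

We give the vertices independent uniform labels, which serve only to break ties. An object is \emph{equivariant} if it is defined from the labelled tree without reference to the root. We use two standard facts from \cite{AL}.

The first is the mass transport principle. Consider an equivariant family of disjoint finite vertex sets, and let $I_o$ be the member containing $o$, if there is one. The \emph{intensity} of the family is $\EE[|I_o|^{-1};I_o\text{ exists}]$. For every equivariant $F\ge0$,
\begin{equation}\label{eq:mtp}
\EE[F(o);I_o\text{ exists}]=\EE\Big[\frac1{|I_o|}\sum_{x\in I_o}F(x);\ I_o\text{ exists}\Big].
\end{equation}

The second is that $\tr X=\EE X_{oo}$ is a trace on the von Neumann algebra of bounded equivariant operators. Hence the min--max principle holds: for self-adjoint $X$ and a projection $P$ in this algebra,
\begin{equation}\label{eq:minmax}
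\begin{aligned}
PXP\ge EP&\ \Longrightarrow\ \tr\one_{[E,\infty)}(X)\ge\tr P,\\
PXP\le EP&\ \Longrightarrow\ \tr\one_{(E,\infty)}(X)\le1-\tr P.
\end{aligned}
\end{equation}
The same is true on the universal cover of a finite graph with a uniform root.

\section{Lifshitz tail}\label{sec:tail}

This section proves Theorem \ref{thm:tail}, and all estimates in it have the uniformity stated there. We realize $\T$ inside the rooted $\Delta$-regular tree: each vertex draws its degree independently and keeps the corresponding number of its first children.

\subsection{Step 1. Clean sets}
A \emph{defect} is a vertex of degree less than $\Delta$, and $D$ is the set of defects. Fix a large integer $L$. A vertex $x$ is \emph{clean} if it has a neighbor $y$ such that there is no defect within distance $L$ of $x$, except possibly in the branch through $y$.

\begin{lemma}\label{lem:animal}
If $L$ is large enough, then for every $n\ge1$ the probability that some connected set $S\ni o$ of size $n$ has at least $3n/4$ clean vertices is at most $e^{-n}$.
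\end{lemma}

\begin{proof}
There are at most $(e\Delta)^n$ choices of $S$. Since $S$ is a tree, at most $n/(K-1)\le n/2$ of its vertices have $K$ or more neighbors in $S$. So at least $n/4$ clean vertices have two children outside $S$. For each of them, one such child has degree $\Delta$, together with its descendants for $L-1$ generations. These subtrees are disjoint and can be chosen in at most $(\Delta+1)^n$ ways. The probability is thus at most $\big(e\Delta(\Delta+1)\hat p_\Delta^{K^{L-1}/4}\big)^n$.
\end{proof}

The next two lemmas are deterministic and are proved in Appendix \ref{app:det}. Put $\delta=1/(4\sqrt K)$.

\begin{lemma}\label{lem:det}
There is $\kappa>0$ such that the following holds for large $t$. If every connected set of clean vertices in $S$ has at most $\kappa K^t$ elements, then for every $z\in S$,
\[
A_S+\delta\one_{D\cap S}+\delta e_ze_z^*\le E(t).
\]
\end{lemma}

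\begin{lemma}\label{lem:sub}
Let $f\ge0$ be a function on a tree with degrees at most $\Delta$. Suppose that $Af\ge E(t)f$ away from $z$ and that $(Af)_z\ge\frac32\sqrt Kf_z$. Then $\|f\|^2\ge ct^3f_z^2$.
\end{lemma}

Remove from $\T$ all components of the set of clean vertices that have more than $\kappa K^t$ elements. Lemmas \ref{lem:animal} and \ref{lem:det} and \eqref{eq:minmax} give
\begin{equation}\label{eq:upper}
\tr\one_{(E(t),\infty)}(A+\alpha\one_D)\le e^{-\kappa K^t},\qquad 0\le\alpha\le\delta.
\end{equation}
This implies the upper bound in \eqref{eq:tail}.

\begin{lemma}\label{lem:balls}
For $\rho\ge1$ and $E>0$ we have $\PP(\lambda(B_\rho(o))\ge E)\le K^{C\rho}\cN(E)$. The probability that $B_\rho(o)$ contains two disjoint connected sets $S$ with $\lambda(S)\ge E$ is at most $K^{C\rho}\cN(E)^2$. The latter bound also holds for the probability that it contains a connected set whose second eigenvalue is at least $E$.
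\end{lemma}

\begin{proof}
Keep each vertex $x$ with $\lambda(B_\rho(x))\ge E$ whose label is the smallest in $B_{2\rho+1}(x)$. The balls around these vertices are disjoint and non-adjacent. Apply \eqref{eq:minmax} to the span of their Perron vectors to get the first bound.

Two disjoint connected sets are separated by an edge. By mass transport we may take it to be the first edge at $o$, at the cost of a factor $K^{C\rho}$. The two sides of this edge are independent, and the first bound applies to each with radius $2\rho+1$.

Finally, a second eigenvector of a connected set takes both signs. A component of its positive set and a component of its negative set both have norm at least the eigenvalue.
\end{proof}

With probability at least $\exp(-CK^t)$, the ball $B_{\lceil t\rceil}(o)$ has no defect, and its norm then exceeds $E(t)$. Lemma \ref{lem:balls} now gives the lower bound in \eqref{eq:tail}.

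\subsection{Step 2. Islands}
From now on $t$ is a large integer, and
\[
r=t^4,\qquad R=t^{10},\qquad\eta=e^{-t^6},\qquad\sigma=\sigma(t).
\]
Note that $K^{CR}=\exp(o(K^t))$. The \emph{core} is the set of $x$ with $\lambda(B_r(x))>E(t-3)$. An \emph{island} is a connected component of the set of vertices within distance $R$ of the core. When branches are added to the tree, the core and the islands can only grow.

Let $S$ be a finite connected set disjoint from the core. Root it, and cut the edges below all levels in one residue class modulo $r$. Each piece lies in the $r$-ball around its top vertex. Averaging over the $r$ residue classes, and then exhausting by finite sets, gives
\begin{equation}\label{eq:offcore}
\lambda(\T\setminus\text{core})\le\tfrac r{r-1}E(t-3)\le E(t-2).
\end{equation}

Next let $S$ be any vertex set, and let $f$ be a unit vector in the spectral subspace of $A_S$ for $[E(t-1),\infty)$. Write $f=A_S^{R-1}f'$ with $\|f'\|\le E(t-1)^{1-R}$. A walk of length $R-1$ started at distance at least $R$ from the core avoids the core. So \eqref{eq:offcore} yields
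\begin{equation}\label{eq:decay}
\|f\one_{\{\operatorname{dist}(\cdot,\text{core})\ge R\}}\|\le\Big(\frac{E(t-2)}{E(t-1)}\Big)^{R-1}\le\eta^{10}.
\end{equation}
In particular, a unit eigenvector $\psi$ of an island with eigenvalue $\Lambda\ge E(t-1)$ satisfies
\begin{equation}\label{eq:quasi}
\|(A_\T-\Lambda)\psi\|\le\Delta\eta^{10}.
\end{equation}

Call an island \emph{good} if it contains a vertex $v$ with the following property: in every connected set containing $v$ of size at least $C_1K^t$, fewer than $3/4$ of the vertices are clean. Other islands are \emph{bad}. By Lemma \ref{lem:animal} and \eqref{eq:tail}, we can fix $C_1$ so that
\begin{equation}\label{eq:bad}
\PP(o\text{ lies in a bad island})\le\beta:=2e^{-C_1K^t}\le\cN(E(t+4))^2.
\end{equation}

\begin{lemma}\label{lem:good}
Let $I$ be a good island.
\begin{enumerate}
\item It has diameter at most $C_2R$ and at most $K^{Cr}$ core vertices.
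\item Let $W$ be the union of those components of the set of clean vertices of $I$ that have more than $\kappa K^{t/2}$ elements. Then $|W|\le C_1K^t$.
\item In every connected $S\subset I$ with $|S|\ge C_1K^t$, at least $|S|/5$ vertices are not clean.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider disjoint connected sets of clean vertices, each of size more than $\kappa K^{t/2}$ and each meeting $B_{R^2}(v)$. Joining them to $v$ by paths increases their total size by a factor $1+o(1)$. Their total size is therefore less than $C_1K^t$.

By Lemma \ref{lem:det}, the $r$-ball around a core vertex contains a connected clean set of size more than $\kappa K^{t-3}$. So the core vertices in $B_{R^2/2}(v)$ are covered by boundedly many balls of radius $2r$. This proves (1), and then (2). For (3), join $S$ to $v$ by a path.
\end{proof}

\subsection{Step 3. The Perron vector of an island}

\begin{lemma}\label{lem:perron}
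Let $I$ be a good island with $\Lambda=\lambda(I)\ge E(t-1)$, and let $\psi$ be its positive unit eigenvector.
\begin{enumerate}
\item $\|\psi\|_\infty^2\asymp t^{-3}$ and $\sum_{x\in D}\psi_x^2\le Ct^{-3}$.
\item For $\sigma\le a\le\|\psi\|_\infty^2$, at least $ct^{-3}/a$ vertices satisfy $a/\Delta^2\le\psi_x^2<a$.
\item At least $cK^t$ defects satisfy $\psi_x^2\ge c\sigma$.
\item Some core vertex satisfies $\psi_x^2\ge K^{-Cr}$.
\item $\sum_{x\notin W}\psi_x^2\le C/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalue equation gives the Harnack inequality $\psi_y\ge\psi_x/\Delta$ for neighbors in $I$. For $S\subset I$ it also gives
\begin{equation}\label{eq:flux}
\ip{\psi\one_S}{(\Lambda-A_S)\psi\one_S}=\sum_{x\in S,\ y\in I\setminus S,\ x\sim y}\psi_x\psi_y.
\end{equation}
By \eqref{eq:decay}, a vertex with $\psi_x^2\ge\eta$ has all its neighbors in $I$.

(1) Since $W$ is a forest of size at most $C_1K^t$, deleting a set $Y$ of boundedly many vertices leaves no connected clean set of size more than $\kappa K^{t-2}$. Apply \eqref{eq:flux} to $S=I\setminus Y$, and Lemma \ref{lem:det} with $t-2$:
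\[
ct^{-3}\|\psi\one_S\|^2+\delta\|\psi\one_{D\cap S}\|^2\le C\|\psi\|_\infty^2.
\]
Also $\|\psi\one_Y\|^2\le C\|\psi\|_\infty^2$, and Lemma \ref{lem:sub} gives $\|\psi\|_\infty^2\le Ct^{-3}$. These bounds imply (1).

(2) Let $\psi$ attain its maximum at $z$, and let $S_a$ be the component of $z$ in $\{\psi^2\ge a\}$. On its outer boundary $\partial S_a$ we have $a/\Delta^2\le\psi^2<a$. Since all degrees are at least $3$, we have $|S_a|\le|\partial S_a|\le\Delta|S_a|$. If $|S_a|>\kappa K^{t-1}$ we are done, because $t^{-3}/a\le K^t$. Otherwise Lemma \ref{lem:det} and \eqref{eq:flux} give $\delta\psi_z^2\le\Delta a|\partial S_a|$.

(3) The proof of (2) shows that $|S_\sigma|\ge cK^t$. Adding the outer boundary at least doubles a connected set. After boundedly many such additions we have a connected set of size at least $C_1K^t$ on which $\psi^2\ge c\sigma$. By Lemma \ref{lem:good}(3), a fifth of its vertices are within distance $L$ of a defect. Now use the Harnack inequality.

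(4) Apply \eqref{eq:flux} and \eqref{eq:offcore} to the non-core part of $I$. The mass of $\psi$ on the core is then at least $ct^{-6}$, and Lemma \ref{lem:good}(1) applies.

(5) Take $S=I\setminus W$. By Lemma \ref{lem:det} with $t/2$, the left side of \eqref{eq:flux} is at least $ct^{-2}\|\psi\one_S\|^2$. A vertex of $S$ adjacent to $W$ is not clean, so it is within distance $L$ of a defect in $I$ or of the boundary of $I$. By (1), \eqref{eq:decay} and the Harnack inequality, the right side is at most $Ct^{-3}$.
\end{proof}

\subsection{Step 4. Continuity}
Let $\cN_1(E)$ be the intensity of good islands with $\lambda(I)\ge E$.

\begin{proposition}\label{prop:cont}
Uniformly in $E(t)\le E\le E(t+3)$ and $|E'-E|\le5\eta$, we have $\cN(E')=(1+o(1))\cN_1(E)$ as $t\to\infty$.
\end{proposition}

\begin{proof}
We first show that for $E\ge E(t-1)$,
\begin{equation}\label{eq:sperner}
\cN_1(E)\le(1+o(1))\cN_1(E+\eta)+2\beta.
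\end{equation}
We use the antichain argument that goes back to Erd\H os \cite{Erd}.

Let $\mathcal W$ be the event that $o$ is a core vertex of a finite island with $\lambda(I)\in[E,E+\eta)$ and $\psi_o^2\ge K^{-Cr}$. Let $\mathcal U$ be the event that $o$ is a core vertex of an island with $\lambda(I)\ge E+\eta$. By \eqref{eq:mtp} and Lemmas \ref{lem:good}(1) and \ref{lem:perron}(4),
\[
\PP(\mathcal W)\ge\cN_1(E)-\cN_1(E+\eta),\qquad\PP(\mathcal U)\le K^{Cr}\cN_1(E+\eta)+\beta.
\]

Put $\ell=t^5$. The $J=2^\ell$ vertices at depth $\ell$ reached through first and second children always belong to $\T$. Write the degree of such a vertex $x$ as $\Delta$ if $\omega_x=1$, and as an independent value below $\Delta$ if $\omega_x=0$. The $\omega_x$ are independent Bernoulli variables of mean $\hat p_\Delta$. Condition on all other variables.

Suppose that $\omega\in\mathcal W$ and $\omega'>\omega$. Then some $x$ with $\psi_x^2\ge\Delta^{-2\ell}K^{-Cr}$ acquires a new neighbor $y$, which belongs to the new island. The test vector $\psi+\Lambda^{-1}\psi_xe_y$ shows that the norm of the island increases by at least $c\psi_x^2>\eta$. So $\omega'\in\mathcal U$.

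Sample $\omega$ by choosing a uniform maximal chain in $\{0,1\}^J$ and an independent binomial level $\xi$. At most one level $j$ of the chain lies in $\mathcal W$, and all higher levels then lie in $\mathcal U$. For every $j$,
\[
\PP(\xi=j)\le J^{-1/4}\PP(\xi>j)+\exp(-J^{1/4}).
\]
Indeed, if $j\le\hat p_\Delta J+J^{2/3}$, the next $J^{1/3}$ point masses are all at least $c\,\PP(\xi=j)$. Otherwise Hoeffding's inequality applies. Hence $\PP(\mathcal W)\le J^{-1/4}\PP(\mathcal U)+\beta$. Since $J^{-1/4}K^{Cr}\to0$, this proves \eqref{eq:sperner}.

By \eqref{eq:minmax}, $\cN_1(E)\le\cN(E)$. By \eqref{eq:decay}, the direct sum of the adjacency operators of the islands is at least $E-\eta$ as a form on the range of $\one_{[E,\infty)}(A_\T)$. Hence \eqref{eq:minmax} bounds $\cN(E)$ by $\beta$ plus the intensity of eigenvalues of good islands in $[E-\eta,\infty)$. This gives
\begin{align*}
\cN(E)&\le K^{CR}\cN_1(E-\eta)+\beta,\\
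\cN(E)&\le\cN_1(E-\eta)+K^{CR}\cN(E-\eta)^2+\beta,
\end{align*}
where the second line uses Lemma \ref{lem:balls}.

In the range considered, the first line, \eqref{eq:tail} and \eqref{eq:bad} show that $\beta=o(\cN_1)$. So by \eqref{eq:sperner}, a shift of $O(\eta)$ changes $\cN_1$ by a factor $1+o(1)$. The first line and \eqref{eq:tail} then show that the quadratic term in the second line is $o(\cN_1(E))$.
\end{proof}

\subsection{Step 5. Adding and deleting branches}
We prove that for $E(t)\le E\le E(t+3)$,
\begin{align}
\cN(E+c\sigma)&\ge c\,\cN(E),\label{eq:raise}\\
\cN(E-C\sigma)&\ge2\,\cN(E).\label{eq:lower}
\end{align}
Iterating these inequalities gives \eqref{eq:ratio} and completes the proof of Theorem \ref{thm:tail}.

\begin{proof}[Proof of \eqref{eq:raise}]
Let $\mathcal A$ be the event that $o$ is a defect in a good island with $\Lambda\ge E$ and $\psi_o^2\ge c\sigma$. By Lemma \ref{lem:perron}(3), \eqref{eq:mtp} and Proposition \ref{prop:cont}, we have $\PP(\mathcal A)\ge cK^t\cN(E)$.

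On $\mathcal A$, attach independent branches to $o$ until it has degree $\Delta$, and condition the first new neighbor $y$ to be a defect. The resulting measure on trees is at most $C$ times the law of $\T$. Let $I^+$ be the new island of $o$, with norm $\Lambda^+$. By \eqref{eq:bad} and Lemma \ref{lem:balls}, after discarding probability $o(\cN(E))$ we may assume that $I^+$ is good and that its second eigenvalue is less than $E$. Let $\phi$ be its Perron vector.

For $f=\psi+\Lambda^{-1}\psi_oe_y$ we have $\|f\|^2\le2$ and
\[
\Lambda^{-1}\psi_o^2=\ip f{(A_{I^+}-\Lambda)f}\le(\Lambda^+-\Lambda)\ip f\phi^2.
\]
So $\Lambda^+\ge E+c\sigma$. By \eqref{eq:quasi} and the Harnack inequality,
\[
(\Lambda^+-\Lambda)\ip f\phi=\ip{(A_{I^+}-\Lambda)f}\phi\le C\psi_o\phi_y+C\eta^{10}.
\]
Together these give $\phi_y^2\ge c\sigma$. By Lemma \ref{lem:perron}(1), at most $Ct^{-3}/\sigma=CK^t$ vertices of $I^+$ are adjacent to a defect with this property. So \eqref{eq:mtp} gives $\PP(\mathcal A)\le CK^t\cN(E+c\sigma)+o(\cN(E))$.
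\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
Let $\gamma=c_0t^{-3}$. Iterating \eqref{eq:raise} gives $\cN(E-\gamma)\le e^{Cc_0K^t}\cN(E)$. Fix $c_0$ so small that $K^{CR}\cN(E-\gamma)^2=o(\cN(E))$. By Lemma \ref{lem:balls}, the good islands with $\Lambda\ge E$ and second eigenvalue less than $E-\gamma$ have intensity at least $\cN(E)/2$.

Fix a large integer $m$. Constants without a subscript $m$ will not depend on it. Let $\mathcal B$ be the event that $o$ lies in such an island $I$, that $o$ has degree $\Delta$, that $\sigma\le\psi_o^2<\Delta^{2m}\sigma$, and that the first branch at $o$ carries the most mass of $\psi$. Sum Lemma \ref{lem:perron}(2) over $a=\Delta^{2i}\sigma$, $1\le i\le m$, and subtract the mass on defects. By \eqref{eq:mtp} and symmetry of the branches,
\begin{equation}\label{eq:out}
\EE[\psi_o^2;\mathcal B]\ge(cm-C)t^{-3}\cN(E).
\end{equation}

Choose $j<\Delta$ with $p_j\ge c$, and delete the last $\Delta-j$ branches at $o$. The resulting measure on trees is again at most $C$ times the law of $\T$. Let $I'$ be what remains of $I$, with Perron eigenpair $(\Lambda',\phi)$. By \eqref{eq:flux} we have $0<\Lambda-\Lambda'\le C\psi_o^2$, and the spectral gap of $I$ then gives $\ip\phi\psi\ge1/2$. We claim that $\phi_o\ge c\psi_o$.

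First, $G=(\Lambda+t^{-3}-A_I)^{-1}$ has bounded diagonal entries. Indeed, if $f=Ge_y$ and $f_y$ is large, then Lemma \ref{lem:sub} applies at $y$, and $f_y=\ip f{G^{-1}f}\ge t^{-3}\|f\|^2\ge cf_y^2$.

Let $w$ be the indicator of the deleted neighbors of $o$. Then $(A_I-\Lambda')\phi=\phi_ow$ and $\ip\phi w=0$. Let $(\Lambda_i,\psi_i)_{i\ge2}$ be the remaining eigenpairs of $I$. Since $\Lambda'-\Lambda_i\ge\gamma/2$, expanding $\phi$ in eigenvectors gives
\[
\frac{\ip\psi w^2}{\Lambda-\Lambda'}=\sum_{i\ge2}\frac{\ip{\psi_i}w^2}{\Lambda'-\Lambda_i}\le C\ip w{Gw}\le C.
\]
Therefore
\[
\phi_o=\frac{(\Lambda-\Lambda')\ip\phi\psi}{\ip\psi w}\ge c\ip\psi w\ge c\psi_o,
\]
as claimed.

Apply \eqref{eq:decay} to $\phi$ in the new tree. It shows that $o$ lies in an island $I^-\subset I'$ of that tree. With \eqref{eq:flux} and $\phi_o^2\ge c\sigma$, it also shows that $\lambda(I^-)\ge\Lambda'-\eta^{10}$. By interlacing, $I'$ has spectral gap at least $\gamma/2$, so the Perron vector of $I^-$ is within $\eta$ of $\phi$.

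Thus $o$ is now a defect in an island of norm at least $E-C_m\sigma$, whose Perron vector is at least $c\psi_o$ at $o$. Lemma \ref{lem:perron}(1) and \eqref{eq:mtp} give
\[
\EE[\psi_o^2;\mathcal B]\le Ct^{-3}\cN(E-C_m\sigma)+C\beta.
\]
Compare this with \eqref{eq:out} and take $m$ large.
\end{proof}

\section{Counting estimate}\label{sec:count}

We work in the configuration model, where a loop contributes $2$ to the diagonal of $A$. Let $H$ be one of $A$, $-A$ and $A+\delta\one_D$. Let $\nu_N$ be the mean spectral measure of $H$ at the root of the tree with degree law $(N_j/N)_j$. Let $\widetilde H$ be the lift of $H$ to the universal cover, and put
\[
\widetilde\Tr\,\varphi(H)=\sum_x\varphi(\widetilde H)_{\tilde x\tilde x},
\]
where $\tilde x$ is any lift of $x$. For test functions, $\|\varphi\|$ denotes the $C^{10}$ norm on $[-\Delta-1,\Delta+1]$.

\begin{lemma}[First order expansion]\label{lem:poly}
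There are compactly supported distributions $\nu_1$ and $\tilde\nu_1$, depending only on $p$ and the choice of $H$ and bounded by $C\|\varphi\|$, such that for all degree sequences
\[
|\EE\Tr\varphi(H)-N\nu_N(\varphi)-\nu_1(\varphi)|\le C\|\varphi\|\Big(\frac1N+\max_j\Big|\frac{N_j}N-p_j\Big|\Big).
\]
The same holds with $\widetilde\Tr$ and $\tilde\nu_1$.
\end{lemma}

\begin{proof}
We follow the method of \cite{CGTV}. Let $f$ be a polynomial of degree at most $q$, where $q\ge1$, with $|f|\le1$ on $[-\Delta-1,\Delta+1]$. Put $x_j=N_j/M$ and $y=1/M$.

A closed walk traces a connected multigraph with $e\le q$ edges and $v\le e+1$ vertices. Suppose that $v_j$ of these have degree $j$ in $\mathcal G$. For a fixed pattern of half-edges, the expected number of copies divided by $M$ is
\[
y^{e+1-v}\prod_j\prod_{i=0}^{v_j-1}(x_j-iy)\Big/\prod_{i=1}^e(1-(2i-1)y).
\]
Thus for $M>2q$ we have $M^{-1}\EE\Tr f(H)=\Psi(x,y)=P(x,y)/Q(y)$. Here $Q(y)=\prod_{i=1}^q(1-(2i-1)y)$ and $\deg P\le q+1$. Only trees contribute at $y=0$, so $M\Psi(x,0)=N\nu_N(f)$.

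Consider the convex body $\{x\ge0,\ \sum_jjx_j=1\}\times[0,1]$, with last coordinate $y'=C_0q^2y$. On it $1/2\le Q\le1$. At points that come from degree sequences we have $|P|\le1$, and these points form a $C/(C_0q^2)$-net.

Markov's inequality on a convex body \cite{Wil} states that $\sup|\nabla P|\le C(\deg P)^2\sup|P|$, where $C$ depends only on the body. For large $C_0$ it follows that $\sup|P|\le2$. Applying the inequality again gives
\[
|\partial_y\Psi|\le Cq^4,\qquad|\nabla_x\partial_y\Psi|\le Cq^6,\qquad|\partial_y^2\Psi|\le Cq^8.
\]
Define $\nu_1(f)$ as $\partial_y\Psi(x,0)$ at the point $x$ corresponding to $p$. Taylor's formula gives the claim for $f$, with $q^8$ in place of $\|\varphi\|$, when $M\ge C_0q^2$. For smaller $M$ that bound is trivial.

For smooth $\varphi$, sum over its Chebyshev expansion, whose coefficients are $O(\|\varphi\|q^{-10})$. For $\widetilde\Tr$, count only null-homotopic walks.
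\end{proof}

Fix a smooth nondecreasing function $h$ that vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Put $h_\eps(x)=h((x-E_*)/\eps)$.

\begin{lemma}[Almost positivity]\label{lem:pos}
If $\eps$ is small and $\varphi\ge0$ is supported in $[E_*-2\eps,\infty)$, then
\begin{equation}\label{eq:pos}
\nu_1(\varphi)\ge-\exp(-e^{c/\sqrt\eps})\|\varphi\|.
\end{equation}
Moreover, $\nu_1(h_\eps)$ has a finite limit as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
The distribution $\nu_1$ does not depend on $N$. So we may apply Lemma \ref{lem:poly} to an auxiliary graph of any large size $n$, with degree proportions $p+O(1/n)$. The trace is nonnegative, so \eqref{eq:upper} gives
\[
\nu_1(\varphi)\ge-\big(n\exp(-e^{c/\sqrt\eps})+C/n\big)\|\varphi\|.
\]
Optimizing $n$ and decreasing $c$ proves \eqref{eq:pos}.

Apply \eqref{eq:pos} to $h_\eps$, and to $h_\eps-h_{\eps'}$ for $\eps/2\le\eps'\le\eps$, and sum over dyadic scales. This gives $-\eps\le\nu_1(h_{\eps'})\le\nu_1(h_\eps)+\eps$ for all $\eps'\le\eps$. So the limit exists.
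\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Part (1) is proved in Appendix \ref{app:out}. For (2), let $\eta=e^{-t^6}=N^{-o(1)}$. Choose $0\le\varphi\le1$ that equals $1$ on the given interval, is supported in $[E-\eta,E_*-1/(2\log N)]$, and has $\|\varphi\|\le C\eta^{-10}$. By Lemma \ref{lem:poly}, the expected count is at most $N\cN_N(E-\eta)+\nu_1(\varphi)+o(1)$.

Put $\eps_1=E_*-E(t-1)\asymp t^{-2}$ and $\eps_2=1/(4\log N)$. Then $h_{\eps_1}-h_{\eps_2}-\varphi\ge0$, and Lemma \ref{lem:pos} gives
\[
\nu_1(\varphi)\le\nu_1(h_{\eps_1})-\nu_1(h_{\eps_2})+C\eta^{-10}\exp(-e^{ct})=o(1).\qedhere
\]
\end{proof}

\section{Poisson statistics and localization}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Section \ref{sec:tail} to the degree law $(N_j/N)_j$. Choose the integer $t$ with $E(t+1)\le\cL_N<E(t+2)$. By \eqref{eq:tail}, $t=\tau+O(1)$. This gives the expansion of $\cL_N$ and shows that $\sigma\asymp\sigma_N$.

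For fixed $y>0$, let $E_y=\sup\{E:N\cN_N(E)\ge y\}$. By \eqref{eq:ratio} and Proposition \ref{prop:cont},
\begin{equation}\label{eq:quant}
E_y=\cL_N+O(\sigma),\qquad N\cN_N(E_y\pm3\eta)\to y,\qquad N\cN_N(E(t+3))\to0.
\end{equation}

Fix $x>0$. Call a vertex a \emph{leader} if it has the smallest label in an island of diameter at most $C_2R$ whose norm $\Lambda$ lies in $[E_x,E(t+3))$. This property and the island are determined by the ball of radius $\rho=CR$. Call a leader \emph{marked} if there is no other leader within distance $3\rho$. For $0<y\le x$, Proposition \ref{prop:cont} and \eqref{eq:minmax} show that
\[
\PP(o\text{ is a leader with }\Lambda\ge E_y)=(y+o(1))/N.
\]
By Lemma \ref{lem:balls}, the same holds with ``marked'' in place of ``a leader''.

A vertex $v$ of $\mathcal G$ is called marked if $B_{5\rho}(v)$ is a tree in which $v$ is marked. We write $(\Lambda_v,\psi_v)$ for the Perron eigenpair of its island. Marked vertices are more than $3\rho$ apart.

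In the configuration model, expose the balls around a fixed number of uniformly chosen vertices, one edge at a time. These balls have $N^{o(1)}$ vertices. So the probability that they are disjoint trees of prescribed shapes is $1+o(1)$ times the product of the Galton--Watson probabilities, uniformly in the shapes.

The same is true for the simple graph. Indeed, for bounded degrees, the configuration model is simple with probability $\exp(-\bar K/2-\bar K^2/4)+o(1)$, where $\bar K=\sum_j(j-1)\hat p_j$ \cite{Bol}. Exposing the trees does not change this limit.

We bound the joint factorial moments of the numbers of marked vertices in disjoint energy intervals. For the upper bound, use leaders with disjoint $\rho$-balls. For the lower bound, use marked vertices with disjoint $5\rho$-balls. The two bounds agree asymptotically. Hence the points $N\cN_N(\Lambda_v)$ converge to a Poisson process of intensity one on $[0,x]$, and their number $X$ satisfies $\EE X\to x$.

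The vectors $\psi_v$ have well separated supports. By \eqref{eq:quasi}, $A$ is within $C\eta^{10}$ in norm of a symmetric matrix having all $(\Lambda_v,\psi_v)$ as eigenpairs. By Weyl's inequality, the $\Lambda_v$ can be matched injectively with eigenvalues of $A$ at distance at most $C\eta^{10}$.

So the number $X'$ of eigenvalues in $[E_x-\eta,E_*-1/\log N]$ is at least $X$. In the configuration model, Proposition \ref{prop:count}(2) and \eqref{eq:quant} give $\EE X'\le x+o(1)$. Therefore $X'=X$ with high probability. This passes to the simple graph, since the probability of simplicity is bounded below.

Taking $x$ large and using Proposition \ref{prop:cont} proves (2). Part (3) follows from (2) and \eqref{eq:ratio}.

Islands are bipartite, so changing the sign of $\psi_v$ on one side gives an approximate eigenvector for $-\Lambda_v$. The same argument then applies to $-A$. Together with Proposition \ref{prop:count}(1), this proves (1).

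Finally, (2) and Proposition \ref{prop:cont} show that, with high probability, each of $\mu_1,\dots,\mu_k$ is at distance at least $\eta$ from all other eigenvalues. Each $u_i$ is then, up to sign, within $C\eta^9$ of some $\psi_v$. Since $N\beta\to0$, with high probability the islands of all marked vertices satisfy Lemma \ref{lem:good}(2) and Lemma \ref{lem:perron}(1),(5). This proves (4).
\end{proof}

\appendix

\section{Deterministic estimates on trees}\label{app:det}

\begin{proof}[Proof of Lemma \ref{lem:det}]
We may assume that $S$ is finite and connected, and we root it at $z$. Put $\theta=\pi/t$, $s=(4K)^{L+1}$ and $\kappa=K^{-2s-1}$. Eliminate the vertices from the leaves inward in the matrix $K^{-1/2}(E(t)-A_S-\delta\one_{D\cap S}-\delta e_ze_z^*)$. The pivot at $x\ne z$ is $1/u_x$, where
\[
\frac1{u_x}=2\cos\theta-\bar u_x,\qquad\bar u_x=\frac{\one_D(x)}{4K}+\frac1K\sum_{y\text{ child of }x}u_y.
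\]
We show by induction that $0<u_x\le1+1/s$. This suffices, because the pivot at $z$ is then at least
\[
2\cos\theta-\frac1{2K}-\frac{K+1}K\Big(1+\frac1s\Big)>0.
\]

Let
\[
U(T)=\frac{\sin((T-1)\theta)}{\sin(T\theta)},\qquad1\le T\le t-s.
\]
This function is increasing, and
\[
U(1)=0,\qquad U(s)\ge1-\frac1s,\qquad U(t-s)\le1+\frac1s,\qquad U(T+1)=\frac1{2\cos\theta-U(T)}.
\]
Also $U''/U'=2\theta\cot((t-T)\theta)\le2/s<\log K$, so $U$ is a concave function of $K^T$. The inductive claim is that $u_x=U(T_x)$ for some $1<T_x\le t-s$.

Call a vertex \emph{short} if it has fewer than $K$ children in $S$. Every defect other than $z$ is short. If $x$ is short, then $\bar u_x\le1-1/(2K)$, and so $0<u_x\le1-1/(4K)$ for large $t$. If $x$ is not short and has a child with $u_y\le1-\eps$, where $\eps\ge4K/s$, then similarly $0<u_x\le1-\eps/(4K)$. Hence $T_x\le s$ whenever $x$ or a descendant within $L$ generations is short.

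Call the remaining non-root vertices \emph{full}. They are clean. For a full vertex, Jensen's inequality gives
\[
K^{T_x}\le\sum_{y\text{ child of }x}K^{T_y},
\]
provided the right side is at most $K^{t-s}$. To check this proviso, apply the same inequality repeatedly inside the connected set of full vertices that starts at $x$ and consists of descendants of $x$. That set has at most $\kappa K^t$ elements, so the right side is at most $K\cdot\kappa K^t\cdot K^s=K^{t-s}$. This closes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
Put $\theta=\pi/t$, $b_0=\frac{K+1}Kf_z$ and $b_\ell=K^{-\ell/2}\sum_{\operatorname{dist}(x,z)=\ell}f_x$ for $\ell\ge1$. Summing the hypothesis over spheres gives $b_{\ell+1}+b_{\ell-1}\ge2b_\ell\cos\theta$. Moreover $b_0\le\frac43f_z$ and $b_1\ge\frac32f_z$. Solving the recursion, for $1\le\ell\le t/2$ we get
\[
b_\ell\ge\frac{b_1\sin(\ell\theta)-b_0\sin((\ell-1)\theta)}{\sin\theta}\ge c\ell f_z.
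\]
By Cauchy--Schwarz, the sum of $f^2$ over the $\ell$-th sphere is at least $cb_\ell^2$. Now sum over $\ell$.
\end{proof}

\section{Proof of Proposition \ref{prop:count}(1)}\label{app:out}

We keep the notation of Section \ref{sec:count}. By Lemma \ref{lem:poly} and \eqref{eq:upper}, the expected number of eigenvalues of $H$ in $[E_*-1/\log N,\infty)$ is at most
\begin{equation}\label{eq:outcount}
\EE\Tr h_{1/\log N}(H)=\lim_{\eps\downarrow0}\nu_1(h_\eps)+o(1).
\end{equation}
We write $\nu_1=\tilde\nu_1+\nu_{\rm cyc}$ and treat the two terms separately.

\subsection*{The universal cover}
We claim that for $\varphi$ supported in $[E_*-2\eps,\infty)$,
\begin{equation}\label{eq:cover}
|\tilde\nu_1(\varphi)|\le C\eps^{50}\|\varphi\|.
\end{equation}
Orient the covering tree toward an end, and let $x'$ be the parent of $x$. Then
\[
\ip f{(E_*-A)f}=\sum_x(K^{1/4}f_x-K^{-1/4}f_{x'})^2+K^{-1/2}\sum_x(\Delta-\deg x)f_x^2.
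\]
If $x$ is within distance $\rho\ge1$ of a defect, then $f_x^2$ is at most $C^\rho$ times the sum of the terms along the path to that defect. On a tree $-A$ is unitarily equivalent to $A$, and $\delta<K^{-1/2}$. Hence $\widetilde H\le E_*-C^{-\rho}$ on functions supported within distance $\rho$ of $D$.

Take $\rho=c\log(1/\eps)$. By \eqref{eq:minmax}, $|\widetilde\Tr\,\varphi(H)|$ is at most $\|\varphi\|$ times the number of vertices at distance more than $\rho$ from $D$.

Use an auxiliary graph of size $n\asymp\eps^{-100}$ with degree proportions $p+O(1/n)$. From a given vertex, explore breadth first until $\log^2n$ vertices are found or the component is exhausted. The probability that two exposed edges close cycles is $O(n^{-2}\log^8n)$. Otherwise we find $\log^2n$ vertices within distance $C\log\log n<\rho$. The probability that none is a defect is at most $e^{-c\log^2n}$. So the expected number of far vertices is at most $n^{-1/2}$. Lemma \ref{lem:poly} and \eqref{eq:upper} give \eqref{eq:cover}.

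\subsection*{The cycles}
Write $H=\varsigma A+\alpha\one_D$ with $\varsigma=\pm1$. The moments of $\nu_{\rm cyc}$ are the limiting expected weights of closed walks that are not null-homotopic. Only walks tracing a unicyclic graph contribute. A cycle of length $\ell$ with degrees $j_1,\dots,j_\ell$ has weight $\frac1{2\ell}\prod_i(j_i-1)\hat p_{j_i}$, and $j_i-2$ independent Galton--Watson branches hang from its $i$-th vertex. We write $\mathsf E$ for integration against these weights, without the factor $1/(2\ell)$. The total mass per vertex is $\bar K=\sum_j(j-1)\hat p_j<K$.

Let $g(z)$ be the root entry of $(z-H)^{-1}$ on a branch. It is a power series in $1/z$ with nonnegative coefficients. The tree recursion gives $|g(z)|\le K^{-1/2}$ for $|z|\ge E_*$. Eliminating the branches at a cycle vertex of degree $j$ replaces its diagonal entry by
\[
b=z-\alpha\one_{j<\Delta}-\sum_{i=1}^{j-2}g_i(z),\qquad|b|\ge b_*:=K^{1/2}+K^{-1/2}>2.
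\]
Let $\zeta$ be the smaller eigenvalue of $\prod_i\left(\begin{smallmatrix}b_i&-1\\1&0\end{smallmatrix}\right)$. The maps $\xi\mapsto1/(b_i-\xi)$ preserve the disc $|\xi|\le K^{-1/2}$, and $\zeta$ is the product of the points of their periodic orbit in that disc. So $|\zeta|\le K^{-\ell/2}$.

Insert a phase $e^{i\phi}$ on one edge of the cycle. The determinant of the reduced matrix is $\zeta^{-1}+\zeta-2\varsigma^\ell\cos\phi$. Averaging its logarithm over $\phi$ keeps exactly the null-homotopic walks. Hence for large $z$,
\begin{equation}\label{eq:cyc}
\nu_{\rm cyc}(\log(z-\cdot))=\sum_{\ell\ge1}\frac1\ell\,\mathsf E\log(1-\varsigma^\ell\zeta).
\end{equation}

On the Hardy space of the unit disc, define
\[
(C_bf)(\xi)=\frac1{b-\xi}f\Big(\frac1{b-\xi}\Big),\qquad(C_b)_{mn}=\binom{m+n}nb^{-m-n-1}\quad(m,n\ge0).
\]
We use the following trace formula \cite{Rue}. If $w$ and $\gamma$ are holomorphic near the closed disc, and $\gamma$ maps it into the open disc with fixed point $\xi_0$, then $f\mapsto w\cdot(f\circ\gamma)$ has trace $w(\xi_0)/(1-\gamma'(\xi_0))$. Here it gives
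\[
\Tr(C_{b_1}\cdots C_{b_\ell})=\frac\zeta{1-\zeta^2}.
\]

The operator $\cT_z=\mathsf EC_b$ is trace class, continuous on $|z|\ge E_*$ and analytic on $|z|>E_*$. Put $F(z)=\det(1-\varsigma\cT_z)$. Since $\mathsf E|\zeta|^2\le(\bar K/K)^\ell$, equation \eqref{eq:cyc} becomes
\begin{equation}\label{eq:fred}
\nu_{\rm cyc}(\log(z-\cdot))=\log F(z)+\text{a bounded analytic function on }|z|>E_*.
\end{equation}

For real $b$ we have $(C_b)_{mn}=\int_0^\infty\frac{s^m}{m!}\frac{s^n}{n!}e^{-bs}\,ds$. So $0\le\cT_z\le\bar KC_{b_*}$ for $z\ge E_*$. By the trace formula, the eigenvalues of $C_{b_*}$ are $K^{-1/2},K^{-3/2},\dots$. Thus only the largest eigenvalue $\Theta(z)$ of $\cT_z$ can reach $1$.

The entries of $\cT_z$ are positive, have negative derivative in $z$, and increase strictly with $\alpha$. For $\varsigma=1$ we may therefore choose $\alpha\in\{0,\delta\}$ with $\Theta(E_*)\ne1$. For $\varsigma=-1$ we take $\alpha=0$. If $\varsigma=1$ and $\Theta(E_*)>1$, then $F$ has exactly one zero on $[E_*,\infty)$, a simple zero $z_0>E_*$. In the other cases it has none.

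Let $\nu'$ be $\nu_{\rm cyc}$ minus the unit mass at $z_0$, or $\nu_{\rm cyc}$ if there is no zero. By \eqref{eq:fred}, the Stieltjes transform of $\nu'$ continues analytically across $(E_*,\infty)$. So $\nu'$ vanishes there. Also $\nu'(\log(z-\cdot))$ stays bounded as $z\downarrow E_*$.

We claim that $\lim\nu'(h_\eps)\le0$. The limit exists by Lemma \ref{lem:pos} and \eqref{eq:cover}. Put $z=E_*+\eps$. The function $3\eps/(z-x)-h_\eps(x)$ is nonnegative for $x<z$. Cut it off smoothly between $E_*+\eps/4$ and $E_*+\eps/2$, and split it by a dyadic partition of unity in the distance to $z$.

The piece at scale $d\ge\eps$ has norm at most $C\eps d^{-11}$. By \eqref{eq:pos} and \eqref{eq:cover}, its pairing with $\nu'$ is at least $-C\eps d^{39}$. The part at distance of order one contributes $O(\eps)$. Hence
\[
3\eps\,\nu'\big((z-\cdot)^{-1}\big)\ge\nu'(h_\eps)-C\eps.
\]
If the limit were positive, integrating in $z$ would make $\nu'(\log(z-\cdot))$ unbounded. This proves the claim.

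\subsection*{Conclusion}
If $F$ has no zero, the right side of \eqref{eq:outcount} is $o(1)$. This includes the case $H=-A$.

If $F$ has the zero $z_0$, the right side is at most $1+o(1)$. It then suffices to show that, with high probability, $H$ has an eigenvalue above $E_*$. Take $z\in(E_*,z_0)$. On $\T$, consider a path of length $\ell+1$ from $o$ to $y$, with reduced diagonal entries $b_1,\dots,b_\ell$ at its interior vertices. Keeping only the walks that visit $o$ and $y$ once gives
\[
(z-H)^{-1}_{oy}\ge z^{-2}(C_{b_1}\cdots C_{b_\ell})_{00}.
\]
The expected sum over all such $y$ is therefore at least $z^{-2}(\cT_z^\ell)_{00}\ge c\,\Theta(z)^\ell$, and $\Theta(z)>1$. Hence $\EE\sum_y(z-H)^{-1}_{oy}=\infty$, and there is $m$ with $\EE\sum_y(H^m)_{oy}>E_*^m$.

By local convergence, $N^{-1}\ip\one{H^m\one}$ tends in probability to this expectation. Since $H$ has nonnegative entries, its largest eigenvalue exceeds $E_*$ with high probability. So with high probability it has exactly one eigenvalue in $[E_*-1/\log N,\infty)$. As $A\le A+\alpha\one_D$, the proposition follows.\qed

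\end{document}
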